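\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ZO}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\bbF}{\mathbb F}
\newcommand{\nt}[1]{\mathsf{#1}}
\newcommand{\mir}[1]{\overline{\mathsf{#1}}}
\newcommand{\col}{\mathord{:}}
\newcommand{\node}{\mathord{\bullet}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\vect}{\mathrm{vec}}
\newcommand{\card}{\mathrm{card}}
\newcommand{\body}{\mathrm{body}}
\newcommand{\record}{\mathrm{record}}

\title{The computational power of\\ unambiguous context-free grammars}
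\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unambiguous context-free grammars can be parsed in time $O(n^2)$ by algorithms from the 1960s, and it has remained unclear whether linear time is enough. We show that an unambiguous grammar, on an input of length $n$, can carry out an exhaustive search among $n^{2-o(1)}$ candidates, provided that the search has at most one solution.

Two conditional lower bounds follow: (1) under the randomised Strong Exponential Time Hypothesis, the exponent $2$ of Earley's algorithm is optimal for unambiguous grammars, already for grammars of size $O(\log n)$; and (2) one fixed unambiguous language needs time $n^{2-o(1)}$, unless every injective function with uniform low-depth circuits can be inverted exponentially faster than by brute force. We also prove, without any hypothesis, that (3) some unambiguous language, equal to its own reverse, has no parsing expression grammar; and (4) no recursively enumerable set of unambiguous grammars describes all unambiguous languages, so there is no hardest unambiguous language in the sense of Greibach.
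\end{abstract}

\tableofcontents

\section{Introduction}

A designer of a computer language wants each program to have one parse tree, and wants that tree to be found in linear time. LR grammars guarantee both, and so do Ford's parsing expression grammars (PEGs) \cite{Ford}. Unambiguous context-free grammars ask only for the first property. For them, the algorithms of Earley \cite{Earley} and of Kasami and Torii \cite{KT} take time $O(n^2)$, and this exponent has never been improved.

Much work on linear-time formalisms asks how much of context-free syntax they cover. Aho and Ullman \cite{AU}, and later Ford, asked whether every context-free language has a PEG. Loff, Moreira and Reis \cite{LMR} characterised PEGs by scaffolding automata and showed them to be unexpectedly powerful. Kim and Park \cite{KP} recently used that characterisation to find a linear context-free language with no PEG. Such a separation excludes one method of parsing, and leaves open the question behind it:

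\begin{center}\em
Can every unambiguous context-free grammar be parsed in linear time,\\ or at least in time $O(n^{2-\eps})$?
\end{center}

When ambiguity is allowed, the corresponding question has a conditional answer. Following work of Lee \cite{Lee}, Abboud, Backurs and Vassilevska Williams \cite{ABV} showed that improving the exponent of Valiant's parser \cite{Valiant} would improve the known algorithms for finding cliques. They also noted a quadratic lower bound under the Strong Exponential Time Hypothesis (SETH). For unambiguous grammars we know of no earlier superlinear lower bound on the time of recognition by a random-access machine, even a conditional one. Inaba \cite{Inaba}, who recently obtained expected time $O(n^{1.5})$ on uniformly random words, remarks that he knows of no specific unambiguous grammar that lacks a linear-time parser.

The known reductions stop short of unambiguous grammars for a simple reason. They write down lists of gadgets, and the grammar guesses one gadget from each list. One can arrange that the words \emph{produced by the reduction} have at most one parse tree. But a grammar is unambiguous only if \emph{every} word has at most one, and repeating a gadget, or forging a new one, creates a second tree. A context-free grammar is too weak to check that its input came from the reduction.

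Our main observation is that the grammar does not have to check this. It is enough that any \emph{two} parse trees of the same word check it between them. Each tree verifies half of the steps of certain computations written in the input, and we arrange that different trees verify complementary halves wherever it matters. A word with two parse trees then contains two genuine solutions of the search problem. Splitting a computation between two context-free languages is a classical device of Hartmanis \cite{Hartmanis}, applied to ambiguity by Schmidt and Szymanski \cite{SS}. The work here is to make it succeed for every pair among almost $n^2$ candidate trees.

Section~\ref{sec:prelim} fixes definitions, and Section~\ref{sec:examples} presents three small grammars that serve as building blocks. Section~\ref{sec:search} proves the main result, Theorem~\ref{thm:main}, which reduces a search over $2m$ bits with at most one solution to parsing a word of length about $2^m$. Sections~\ref{sec:applications} and~\ref{sec:unconditional} then establish the following.

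\begin{itemize}
\item Under randomised SETH, no parser for unambiguous grammars $G$ runs in time $|G|^{O(1)}n^{2-\eps}$, or even in time $2^{o(|G|)}n^{2-\eps}$ (Theorem~\ref{thm:seth}).
\item For every injective function on $N$ bits with uniform circuits of depth $o(N)$, there is a \emph{fixed} unambiguous language whose recognition in time $O(n^\gamma)$ would invert the function in time $2^{(\gamma/2+o(1))N}$ (Theorem~\ref{thm:fixed}).
\item There is an unambiguous language $L=L^r$ with no PEG (Theorem~\ref{thm:peg}).
\item Every recursively enumerable set of unambiguous grammars misses some unambiguous \emph{language}. Hence there is no hardest unambiguous language (Theorem~\ref{thm:syntax} and Corollary~\ref{cor:hardest}).
\end{itemize}

The main theorem and the last two items are unconditional, while the time lower bounds are conditional. Under SETH our grammars have size $O(\log n)$. For a fixed grammar we use a hypothesis that we do not know how to derive from SETH.

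\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} The empty word is $\lambda$, and $w^r$ is the reverse of $w$. Logarithms are to base $2$. The group of permutations of five points is $S_5$, with identity $\id$. Algorithms run on a random-access machine with logarithmic word size, and may be randomised, with error probability at most $1/3$.

\begin{definition}
The \emph{size} $|G|$ of a context-free grammar $G$ is the total number of symbols in its rules, and $\cL(G)$ is the language it generates. The grammar is \emph{unambiguous} if every word over its terminal alphabet has at most one parse tree. A language is \emph{unambiguous} if some unambiguous grammar generates it. A grammar is \emph{linear} if each right-hand side has at most one non-terminal.
\end{definition}

All our lower bounds concern \emph{recognition}, that is, deciding whether $w\in\cL(G)$. They therefore apply to parsing as well.

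\begin{definition}\label{def:family}
A \emph{family of formulas} $\Phi$ is given by a Turing machine which, on every input $y\in\ZO^\ast$, halts and outputs a number $m(y)\ge1$ in unary and a Boolean formula $\varphi_y$ over $2m(y)$ variables. We write $t(y)$ for $|y|$ plus the running time. An assignment is written as a pair $(u,v)$ with $u,v\in\ZO^{m(y)}$. The instance $y$ is \emph{good} if $\varphi_y$ has at most one satisfying assignment.
\end{definition}

\begin{definition}[\cite{IP}]
\emph{Randomised SETH} is the statement that for every $\delta>0$ there is a $k$ such that no algorithm decides satisfiability of $k$-CNF formulas on $N$ variables in time $O(2^{(1-\delta)N})$.
\end{definition}

\noindent We use three standard results.

\begin{theorem}[Spira \cite{Spira}, Barrington \cite{Barrington}]\label{thm:barrington}
Given a Boolean formula $\varphi$, one can compute in polynomial time indices $i_1,\dots,i_s$ and permutations $\sigma_{j,0},\sigma_{j,1}\in S_5$, for $1\le j\le s$, such that an assignment $z$ satisfies $\varphi$ if and only if $\sigma_{1,z_{i_1}}\cdots\sigma_{s,z_{i_s}}\neq\id$.
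\end{theorem}

\begin{theorem}[Sparsification \cite{IPZ}]\label{thm:sparse}
For all $k$ and $\eta>0$ there is a constant $D$ such that any $k$-CNF on $N$ variables can be written, in time $2^{\eta N}N^{O(1)}$, as a disjunction of at most $2^{\eta N}$ $k$-CNFs with at most $DN$ clauses each.
\end{theorem}

\begin{theorem}[Isolation \cite{VV}; see {\cite[Ch.~17]{AB}}]\label{thm:isolation}
Let $X\subseteq\bbF_2^N$ be non-empty. Choose uniformly $j\in\{2,\dots,N+1\}$, a $j\times N$ Toeplitz matrix $A$ over $\bbF_2$, and $b\in\bbF_2^j$. With probability at least $1/(8N)$, exactly one $z\in X$ satisfies $Az=b$.
\end{theorem}

The last theorem holds for any pairwise independent family of hash functions. We take Toeplitz matrices because they are described by $O(N)$ bits.

\section{Illustrative Examples}\label{sec:examples}

Each of the following grammars performs one task that the main construction will need.

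\subsection{Splitting a Computation in Two}

We need a version of Hartmanis's device in which one of the two checks touches neither the input nor the output of the computation. We obtain it with the ``reverse and scan'' layout of \cite{LMR}.

\begin{lemma}\label{lem:split}
Let $f$ be a partial function from $\Sigma^\ast$ to $\Sigma^\ast$, computed by a Turing machine. There are an alphabet $\Delta$ of new symbols and unambiguous languages $O\subseteq\Sigma^\ast\Delta^+\Sigma^\ast$ and $I\subseteq\Delta^+$ such that:
\begin{enumerate}
\item If $x,z\in\Sigma^\ast$, $h\in I$ and $xhz\in O$, then $f(x)$ is defined and equals $z$.
\item If $f(x)$ is defined, then there is a word $h_f(x)\in I$ with $x\,h_f(x)\,f(x)\in O$. It can be computed in time polynomial in $|x|$ and the running time of the machine on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
With polynomial overhead, take a deterministic machine with a single one-way infinite tape which halts exactly when $f(x)$ is defined. We require that it then be in state $q_{\mathrm h}$, on the leftmost cell, with $f(x)^r$ followed by blanks on the tape. Rename its tape symbols so that they are new, and write $\hat x$ for the renamed copy of $x$ and $\Box$ for the blank. Let $\Delta$ consist of the tape symbols, the states, and two new separators $\#$ and $\circ$.

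A configuration is a word of tape symbols with one state inserted. A move rewrites it by a rule $\rho\to\rho'$ of the form $qa\to bq'$ or $a'qa\to q'a'b$, and at most one rule applies to any configuration. Define
\begin{align*}
\nt{Start}&=\{\,x\,\#\,(q_0\,\hat x\,\Box^j)^r \mid x\in\Sigma^\ast,\ j\ge1\,\},\\
\nt{Step}&=\{\,c\,\#\,d^r \mid \text{configuration $c$ goes to $d$ in one move}\,\},\\
\nt{End}&=\{\,q_{\mathrm h}\,\hat z^r\,\Box^j\,\#\,z \mid z\in\Sigma^\ast,\ j\ge0\,\},\\
\nt{Flip}&=\{\,c^r\circ c \mid c\text{ is a word of tape symbols and states}\,\}.
\end{align*}
Each has an unambiguous linear grammar that matches symbols from the outside in. For $\nt{Step}$, the rules are $A\to aAa\mid\rho\,B\,(\rho')^r$ and $B\to aBa\mid\#$, where $a$ ranges over tape symbols and $\rho\to\rho'$ over moves. Put
\[
O=\nt{Start}\circ(\nt{Step}\,\circ)^\ast\,\nt{End},
\qquad
I=\#\,(\nt{Flip}\,\#)^+ .
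\]
The separators determine the factorisations, so both languages are unambiguous.

A word $h\in I$ has the form $\#\,c_0^r\circ c_0\,\#\cdots\#\,c_T^r\circ c_T\,\#$. If $xhz\in O$, then cutting at each $\circ$ gives $x\#c_0^r\in\nt{Start}$, $c_i\#c_{i+1}^r\in\nt{Step}$ for $i<T$, and $c_T\#z\in\nt{End}$. So $c_0,\dots,c_T$ is a halting computation on $x$, and $z=f(x)$. Conversely, a halting computation with $T$ moves, started with $T+1$ blanks, gives such an $h$.
\end{proof}

We call $O$ the \emph{outer check} and $I$ the \emph{inner check}. Neither suffices alone to certify that $z=f(x)$. But if one parse tree applies the outer check to a piece of the input, and another applies the inner check to the same piece, then $z=f(x)$. The second tree is still free to compare $x$ and $z$ with other parts of the input.

\subsection{Testing Two Halves of an Assignment}

Fix a family $\Phi$ and an instance $y$. Write $m=m(y)$, and apply Theorem~\ref{thm:barrington} to $\varphi_y$. For $u\in\ZO^m$ put
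\[
(\alpha_j(u),\beta_j(u))=
\begin{cases}
(\sigma_{j,u_{i_j}},\ \id)&\text{if } i_j\le m,\\
(\id,\ \sigma_{j,u_{i_j-m}})&\text{if } i_j>m.
\end{cases}
\]
We treat the elements of $\Pi=S_5\times S_5$ as letters, and define the word
\[
\vect(y,u)=y\;(\alpha_1(u),\beta_1(u))\cdots(\alpha_s(u),\beta_s(u)).
\]
For arbitrary words $e,e'\in\ZO^\ast\Pi^\ast$, write $e\sim e'$ if
\[
e=x\,(\alpha_1,\beta_1)\cdots(\alpha_k,\beta_k),\quad
e'=x\,(\alpha'_1,\beta'_1)\cdots(\alpha'_k,\beta'_k),\quad
\alpha_1\beta'_1\cdots\alpha_k\beta'_k\ne\id,
\]
with the same binary word $x$ and the same $k$. Theorem~\ref{thm:barrington} gives
\begin{equation}\label{eq:match}
\vect(y,u)\sim\vect(y',v)\iff y=y'\text{ and }(u,v)\text{ satisfies }\varphi_y .
\end{equation}

A linear grammar can generate $e$ and $(e')^r$ together, from the outside in, keeping the partial product in its non-terminal. So if we list all $2^m$ words $\vect(y,u)$, and then their reverses, a grammar can guess a satisfying pair. This is the split-and-list reduction of Williams \cite{Williams}, with branching programs in the role they have in \cite{AHVW}. The resulting grammar is ambiguous, since an entry can be repeated or forged.

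\subsection{Giving Addresses to the Entries}\label{sec:address}

To deal with repetitions we place the entries at the leaves of a tree. Let $D$ be an unambiguous language that does not use the symbols $\node$, $[$ and $]$. Binary trees in prefix notation are generated by
\[
\nt{Tree}\to\node\ \nt{Tree}\ \nt{Tree}\ \mid\ [\,D\,].
\]
Say that a word \emph{leads to the address} $u=u_1\cdots u_k\in\ZO^\ast$ if it has the form $p_1\cdots p_k$, where $p_i=\node$ if $u_i=0$, and $p_i$ is $\node$ followed by a tree if $u_i=1$. In a tree, the text before the leaf reached by the path $u$ leads to $u$.

\begin{lemma}\label{lem:address}
The grammar for $\nt{Tree}$ is unambiguous. For each $u$, any word has at most one prefix that leads to $u$, and the factorisation of this prefix as $p_1\cdots p_k$ is unique.
\end{lemma}

\begin{proof}
Count $+1$ for each $\node$ and $-1$ for each closing bracket. By induction, a tree has total $-1$, and its proper prefixes have non-negative totals. Hence no tree is a proper prefix of another. This determines the two subtrees in the first rule. It also determines $p_1,p_2,\dots$ in turn.
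\end{proof}

\section{Unambiguous Search}\label{sec:search}

\begin{theorem}\label{thm:main}
For every family of formulas $\Phi$ there are a context-free grammar $G$ and words $w_y$, for $y\in\ZO^\ast$, with the following properties.
\begin{enumerate}
\item The word $w_y$ has length at least $2^{m(y)}$, and can be computed in time $O(2^{m(y)}t(y)^\kappa)$, where $\kappa$ is an absolute constant.
\item We have $w_y\in\cL(G)$ if and only if $\varphi_y$ is satisfiable.
\item If every instance is good, then $G$ is unambiguous.
\item From $y$ one can compute, in polynomial time, a grammar $G_y$ of size $O(1+|y|/\log(|y|+2))$ such that $w_y\in\cL(G_y)$ if and only if $\varphi_y$ is satisfiable. If this one instance $y$ is good, then $G_y$ is unambiguous.
\end{enumerate}
\end{theorem}

Here is the plan. Each half of $w_y$ is a tree of \emph{records}, one for each $u$. A record holds its own address, a computation, and the output of that computation. A parse tree \emph{opens} one record in each half. It applies the inner check to these two, and the outer check to all others. So if two parse trees open different records in some half, both of those records are genuine.

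The difficult case is that of two trees which open different records on the left and the \emph{same} record on the right. That record never receives the outer check, and it might be a forgery that matches everything. We therefore repeat the test $\sim$ in $m$ \emph{rounds}. In each round a record offers two \emph{cards}, each with a computation of its own. In round $\ell$, the $\ell$-th bit of the address on one side decides which card is opened on the other side. The two left addresses differ in some bit. In that round the two trees open different cards on the right, and each tree completes the verification of the other's card.

\subsection{Formal Definition}

\paragraph{The words.} Let $\Sigma_1=\{0,1,\col\}\cup\Pi$. For $u\in\ZO^{m(y)}$ define
\[
\key(y,u)=u^r\,\col\,y^r .
\]
Let $f_1$ be the partial function on $\Sigma_1^\ast$ that sends each $\key(y,u)$ to $\vect(y,u)$ and is undefined on all other words. Lemma~\ref{lem:split} gives $\Delta_1$, $O_1$ and $I_1$. With two new symbols $\langle$ and $\rangle$, and with $m=m(y)$, put
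\begin{align*}
\card(y,u)&=\langle\ \key(y,u)\ \ h_{f_1}(\key(y,u))\ \ \vect(y,u)\ \rangle,\\
\body(y,u)&=u_1\,\card(y,u)\,\card(y,u)\ \cdots\ u_m\,\card(y,u)\,\card(y,u).
\end{align*}
Let $\Sigma_2=\Sigma_1\cup\Delta_1\cup\{\langle,\rangle\}$. Let $f_2$ be the partial function on $\Sigma_2^\ast$ that sends each $\key(y,u)$ to $\body(y,u)$ and is undefined on all other words. A second application of Lemma~\ref{lem:split}, with fresh symbols and separators, gives $\Delta_2$, $O_2$ and $I_2$. The symbols $[$, $]$, $\node$ and $\$$ are also new. Put
\[
\record(y,u)=[\ \key(y,u)\ \ h_{f_2}(\key(y,u))\ \ \body(y,u)\ ].
\]
Let $T_y$ be the complete binary tree of depth $m$, in prefix notation, whose leaf at address $u$ is $\record(y,u)$. Finally, let $w_y$ be the palindrome
\[
w_y=y\,\col\,T_y\ \ \$\ \ (y\,\col\,T_y)^r .
\]

\paragraph{The grammar.} Take unambiguous grammars for $O_1,I_1,O_2,I_2$, with disjoint sets of non-terminals, and use these four names for their starting symbols. Add the rules
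\begin{align*}
\nt{Head}&\to \nt{Y}\ I_2\\
\nt{Y}&\to 0\,\nt{Y}\,0\ \mid\ 1\,\nt{Y}\,1\ \mid\ \col\ \nt{Path}\ \col\\
\nt{Path}&\to \node\ \nt{Path}\ 0\ \mid\ \node\ \nt{Tree}\ \nt{Path}\ 1\ \mid\ {[}\\
\nt{Tree}&\to \node\ \nt{Tree}\ \nt{Tree}\ \mid\ [\,O_2\,]\\
\nt{Rest}&\to \node\ \nt{Rest}\ \mid\ [\,O_2\,]\ \nt{Rest}\ \mid\ \lambda\\
\nt{Key}&\to 0\,\nt{Key}\ \mid\ 1\,\nt{Key}\ \mid\ \col\,\nt{Key}\ \mid\ \lambda
\end{align*}
and the following rules, which generate the text around the output in card $0$ or card $1$ of a round:
\begin{align*}
\nt{Pre}_0&\to\langle\ \nt{Key}\ I_1 &
\nt{Post}_0&\to{\rangle}\ \langle\,O_1\,\rangle\\
\nt{Pre}_1&\to\langle\,O_1\,\rangle\ \langle\ \nt{Key}\ I_1 &
\nt{Post}_1&\to{\rangle}
\end{align*}
For every non-terminal $\nt X$ introduced so far, add a mirror copy $\mir X$. Its rules are those of $\nt X$, reversed, with each non-terminal replaced by its mirror copy.

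The remaining rules join the two halves. The starting symbol is $\nt S$. Below, $b$ and $c$ range over $\ZO$, and $g,\alpha,\beta,\alpha',\beta'$ range over $S_5$.
\begin{align*}
\nt S&\to\nt{Head}\ \ \nt{Round}\ \ \mir{Head}\\
\nt{Round}&\to b\ \nt{Pre}_c\ \ \nt E_{bc}\ \ \mir{Pre}_b\ c\\
\nt{Round}&\to{]}\ \nt{Rest}\ \ \$\ \ \mir{Rest}\ {]}\\
\nt E_{bc}&\to0\,\nt E_{bc}\,0\ \mid\ 1\,\nt E_{bc}\,1\ \mid\ \nt F^{\id}_{bc}\\
\nt F^g_{bc}&\to(\alpha,\beta)\ \ \nt F^{g\alpha\beta'}_{bc}\ \ (\alpha',\beta')\\
\nt F^g_{bc}&\to\nt{Post}_c\ \ \nt{Round}\ \ \mir{Post}_b\qquad\text{only for } g\ne\id.
\end{align*}
This completes the definition of $G$.

\subsection{The Shape of a Parse Tree}

Let $w$ be \emph{any} word of $\cL(G)$. It contains exactly one $\$$, so $w=W_1\,\$\,W_2^r$. We call $W_1$ and $W_2$ its left and right \emph{halves}. Each half consists of a binary word, called its \emph{header}, then a colon, and then a sequence of symbols $\node$ and blocks enclosed in square brackets. These blocks are its \emph{records}. Square brackets are never nested, so the headers and records depend only on $w$. Records and cards are always understood as occurrences in $w$: two of them are different if they are at different positions.

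Reading off the rules, a parse tree of $w$ has the following properties.

\begin{description}
\item[(P1)] In each half it \emph{opens} one record, namely the one whose opening bracket comes from $\nt{Path}$ or its mirror copy. Every other record belongs to $[\,O_2\,]$.
\item[(P2)] The opened record of a half with header $y$ has the form $[\,u^r\col\,y^r\ h\ z\,]$, with $u$ binary, $h\in I_2$ and $z\in\Sigma_2^\ast$. The text between the first colon of the half and this record leads to the address $u$.
\item[(P3)] The word $z$ is a sequence of \emph{rounds}. Each round is a bit followed by two \emph{cards}, numbered $0$ and $1$, which are blocks enclosed in angle brackets with no such brackets inside. The two opened records have equally many rounds.
\item[(P4)] Suppose round $\ell$ has bit $b$ on the left and bit $c$ on the right. Then the tree \emph{opens} card $c$ of this round on the left, and card $b$ of this round on the right. The other two cards of the round belong to $\langle\,O_1\,\rangle$.
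\item[(P5)] An opened card has the form $\langle\,x\,h\,e\,\rangle$, with $x,e\in\Sigma_1^\ast$ and $h\in I_1$. We call $e$ its \emph{content}. In each round, the content $e$ of the opened left card and the content $e'$ of the opened right card satisfy $e\sim e'$.
\end{description}

Since $\Delta_i$ is disjoint from $\Sigma_i$, the factorisations in (P2) and (P5) are determined by the record or card itself.

\begin{claim}\label{claim:determined}
Two parse trees of $w$ that open the same left record and the same right record are equal.
\end{claim}

\begin{proof}
Consider one half. The symbol $\nt{Head}$ (or its mirror copy) covers everything up to the last $\Delta_2$-symbol of the opened record, and its child $I_2$ covers $h$. The header determines the rules used for $\nt Y$. The word $u$, which is written in the opened record, determines the rules used for $\nt{Path}$. Lemma~\ref{lem:address} then determines the subtrees for $\nt{Tree}$.

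The bits of round $\ell$ determine the $\ell$-th rule used for $\nt{Round}$, and hence the opened cards. These determine the text covered by each $\nt{Pre}$ and $\nt{Post}$, and by the symbols $\nt{Key}$, $I_1$ and $O_1$ below them. The two contents determine the rules used for $\nt E$ and $\nt F$. When the rounds are exhausted, the second rule for $\nt{Round}$ must be used, and $\nt{Rest}$ covers what follows the opened record. Finally, the grammars for $\nt{Key}$, $\nt{Rest}$, $O_i$ and $I_i$ are unambiguous.
\end{proof}

\subsection{Two Parse Trees Give Two Solutions}

Call a record \emph{genuine for} $(y,u)$ if $|u|=m(y)$ and it has the form $[\,\key(y,u)\ h\ \body(y,u)\,]$ with $h\in\Delta_2^+$. Such a record has $m(y)$ rounds, the bit of round $\ell$ is $u_\ell$, and every one of its cards has content $\vect(y,u)$.

\begin{claim}\label{claim:genuine}
Suppose two parse trees of $w$ open different records in a half with header $y$. Then these records are genuine for $(y,u)$ and $(y,u')$, for some $u\ne u'$.
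\end{claim}

\begin{proof}
By (P2), the record opened by the first tree is $[\,x\,h\,z\,]$, with $x=u^r\col\,y^r$, $h\in I_2$ and $z\in\Sigma_2^\ast$. The second tree does not open it, so $xhz\in O_2$ by (P1). Lemma~\ref{lem:split} shows that $f_2(x)$ is defined and equals $z$. Thus the record is genuine for $(y,u)$. Likewise the other record is genuine for some $(y,u')$. If $u=u'$, then (P2) and Lemma~\ref{lem:address} would put the two records at the same position.
\end{proof}

\begin{claim}\label{claim:two}
If $w$ has two different parse trees, then the header of one of its halves is not good.
\end{claim}

\begin{proof}
Call the trees $\tau$ and $\tau'$. By Claim~\ref{claim:determined}, they open different records in some half. Suppose it is the left half, with header $y$. By Claim~\ref{claim:genuine}, these records are genuine for $(y,u)$ and $(y,u')$, where $u\ne u'$. Both addresses have length $m(y)$, so $u_\ell\ne u'_\ell$ for some $\ell$.

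Let $e$ and $e'$ be the contents of the right cards opened in round $\ell$ by $\tau$ and $\tau'$. By (P5),
\begin{equation}\label{eq:both}
\vect(y,u)\sim e\qquad\text{and}\qquad\vect(y,u')\sim e'.
\end{equation}
We show that $e$ and $e'$ are values of $f_1$. There are two cases.
\begin{itemize}
\item The trees open different right records. Then both are genuine by Claim~\ref{claim:genuine}, so the contents of all their cards are values of $f_1$.
\item The trees open the same right record. By (P4), in round $\ell$ of this record, $\tau$ opens card $u_\ell$ and $\tau'$ opens the other card. The card opened by $\tau$ is $\langle\,x\,h\,e\,\rangle$ with $x,e\in\Sigma_1^\ast$ and $h\in I_1$. As $\tau'$ does not open it, $xhe\in O_1$. Lemma~\ref{lem:split} gives $e=f_1(x)$. The same argument applies to $e'$.
\end{itemize}
So $e=\vect(y_1,v)$ and $e'=\vect(y_2,v')$ for some $y_1,y_2,v,v'$. By \eqref{eq:match} and \eqref{eq:both}, we have $y_1=y_2=y$, and both $(u,v)$ and $(u',v')$ satisfy $\varphi_y$. Since $u\ne u'$, the instance $y$ is not good.

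If the trees open different records in the right half, exchange left and right throughout. For the header $y$ of the right half, this gives two satisfying assignments of $\varphi_y$ whose second components differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) On input $\key(y,u)$, the function $f_1$ can be computed in time polynomial in $t(y)$. By Lemma~\ref{lem:split}, so can $\card(y,u)$, and hence $f_2$, and hence $\record(y,u)$. The degrees of these polynomials do not depend on $\Phi$. The word $w_y$ has $2^{m(y)+1}$ records.

(2) A parse tree of $w_y$ opens some $\record(y,u)$ on the left and some $\record(y,v)$ on the right. They have $m(y)\ge1$ rounds, so (P5) and \eqref{eq:match} show that $(u,v)$ satisfies $\varphi_y$. Conversely, suppose $(u,v)$ satisfies $\varphi_y$, and open these two records. The text before each of them leads to the address in its key. Every record and every card of $w_y$ passes both the outer and the inner check. In each round the contents are $\vect(y,u)\sim\vect(y,v)$. Hence the rules derive $w_y$.

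(3) This is Claim~\ref{claim:two}.

(4) Replace the rules for $\nt Y$ by the single rule $\nt Y\to y\,\col\,\nt{Path}\,\col\,y^r$, and change $\mir Y$ accordingly. The parse trees of the new grammar correspond bijectively to those parse trees of $G$ in which both headers are $y$. Its required properties follow from (2) and Claim~\ref{claim:two}.

To reduce the size when $|y|\ge4$, let $k=\lfloor\frac12\log|y|\rfloor$. For each binary word of length $k$, add a non-terminal whose only rule produces that word. Write $y$ and $y^r$ using these non-terminals and fewer than $k$ further bits. This does not change the number of parse trees of any word, and the size becomes $O(|y|/k+k2^k)=O(|y|/\log|y|)$.
\end{proof}

\section{Applications}\label{sec:applications}

We now turn Theorem~\ref{thm:main} into lower bounds. In each application, an instance may also prescribe the values of some variables. This keeps a good instance good. A recogniser therefore lets us \emph{find} the satisfying assignment, by fixing the variables one at a time. Repetition and majority vote make the error negligible, at a cost polynomial in the number of variables.

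\subsection{Optimality of Earley's Algorithm}

\begin{theorem}\label{thm:seth}
Assume randomised SETH. For every $\eps>0$ there is a constant $C$ such that no algorithm decides, in time $O(n^{2-\eps})$, whether a given word of length $n$ is generated by a given unambiguous grammar of size at most $C\log n$. This holds over a fixed terminal alphabet, and nothing is required of the algorithm on ambiguous grammars.

In particular, for no $\eps>0$ can unambiguous grammars be parsed in time $2^{o(|G|)}n^{2-\eps}$.
\end{theorem}

\begin{proof}
Define a family $\Phi$ as follows. An instance $y$ encodes an even number $N=2m$ in unary, a CNF formula on $N$ variables, and a system $Az=b$ over $\bbF_2$ with $A$ a Toeplitz matrix. The formula $\varphi_y$ is their conjunction. Parity has formulas of quadratic size, so $t(y)$ is polynomial in $|y|$. A malformed $y$ is given an unsatisfiable formula. Apply Theorem~\ref{thm:main} to $\Phi$.

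Suppose that for some $\eps\in(0,1]$ an algorithm as in the statement exists for every $C$. Fix $k$, and take a $k$-CNF on $N$ variables, where we may assume that $N$ is even. Apply Theorem~\ref{thm:sparse} with $\eta=\eps/8$. For each resulting formula $\psi$, do the following $O(N)$ times.

Choose a random system as in Theorem~\ref{thm:isolation}, and let $y$ encode it together with $\psi$. Then $|y|=O(N\log N)$, even after adding up to $N$ unit clauses. Hence $|G_y|=O(N)$, while $n=|w_y|$ lies between $2^{N/2}$ and $2^{N/2}N^{O(1)}$. So $|G_y|\le C\log n$ for a constant $C$ that depends only on $k$ and $\eps$. Use the algorithm for this $C$ to search for a satisfying assignment, one variable at a time. Stop any call that exceeds the algorithm's time bound. Accept only if the search ends with an assignment that satisfies $\psi$.

An unsatisfiable formula is never accepted. If $\psi$ is satisfiable, then with probability at least $1/(8N)$ the formula $\varphi_y$ has exactly one satisfying assignment. In that case every grammar used in the search is unambiguous, and the search succeeds with high probability. Thus $O(N)$ repetitions give success probability at least $2/3$. The total time, including the construction of the words, is
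\[
2^{\eps N/8}\cdot 2^{(2-\eps)N/2}\cdot N^{O(1)}=O\bigl(2^{(1-\eps/4)N}\bigr).
\]
As $k$ was arbitrary, this contradicts randomised SETH. For the last assertion, note that $2^{o(|G|)}=n^{o(1)}$ when $|G|\le C\log n$.
\end{proof}

\subsection{A Single Hard Language}

Isolation sometimes fails, which is why the previous proof needs a separate grammar for each instance. When all instances have at most one solution, one grammar suffices.

\begin{theorem}\label{thm:fixed}
Let $g_N:\ZO^N\to\ZO^{\ell(N)}$, for $N\ge1$, be injective functions. Suppose they have circuits of fan-in two and depth $o(N)$ that can be constructed in time $N^{O(1)}$. Then there is an unambiguous context-free language $L_g$ with the following property. If $L_g$ can be recognised in time $O(n^\gamma)$, where $\gamma\ge1$, then every $z\in\ZO^N$ can be recovered from $N$ and $g_N(z)$ in time $2^{(\gamma/2+o(1))N}$.

Consequently, if some such sequence cannot be inverted in time $O(2^{(1-\delta)N})$ for any $\delta>0$, then one fixed unambiguous language cannot be recognised in time $O(n^{2-\eps})$ for any $\eps>0$.
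\end{theorem}

\begin{proof}
Let $y$ encode $N$ in unary, a target $a\in\ZO^{\ell(N)}$, and a prefix of $z$. Let $\varphi_y$ say that $z$ has this prefix and that $g_N(z)=a$. If $N$ is odd, add one variable and force it to be $0$. Malformed instances receive unsatisfiable formulas. Unfolding the circuit into a formula gives $t(y)=2^{o(N)}$ for well-formed $y$.

By injectivity every instance is good, so the grammar $G$ of Theorem~\ref{thm:main} is unambiguous. Put $L_g=\cL(G)$. We recover $z$ with polynomially many membership queries, on words that are constructed in time $2^{N/2+o(N)}$.
\end{proof}

The hypothesis concerns only worst-case inversion by uniform algorithms. A random function from $N$ to $3N$ bits is injective with probability at least $1-2^{-N}$, and inverting it takes $\Omega(2^N)$ queries. The hypothesis asks for one explicit low-depth function that behaves similarly. To rule out linear time, hardness $2^{(1/2+\delta)N}$ for some $\delta>0$ is enough. The language $L_g$ is then outside every class with linear-time recognition. This includes the languages of two-way deterministic pushdown automata \cite{Cook} and of their extension with pointers \cite{RC}.

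\paragraph{A concrete example.} Theorem~\ref{thm:main} also gives an explicit grammar that is provably unambiguous, and for which we know no linear-time parser. Let $p\ge9d^2$ be a prime, and let $\chi$ be the Legendre symbol modulo $p$. Russell and Shparlinski \cite{RS} studied the problem of recovering a monic square-free polynomial $f$ of degree $d\ge1$ from the values $\chi(f(x))$, for $x\in\bbF_p$.

There is at most one solution. Indeed, if $f\ne f'$ were two, then $ff'$ would not be a square, and Weil's bound for character sums would give
\[
p-d\le\sum_{x\in\bbF_p}\chi\bigl(f(x)f'(x)\bigr)\le(2d-1)\sqrt p,
\]
which is false for $p\ge9d^2$.

Let $y$ list $p$, $d$, the $p$ values and a prefix of the solution. Let $\varphi_y$ test that its $d\lceil\log p\rceil$ variables, padded as above, encode $d$ coefficients in $\{0,\dots,p-1\}$ with that prefix, that the discriminant is non-zero, and that the values are right. Instances in which $p$ is not a prime at least $9d^2$ count as malformed. Each operation modulo $p$ has circuits of depth $(\log\log p)^{O(1)}$. So for each fixed $d$ and large $p$ we have $t(y)=p^{O(1)}$, with an exponent independent of $d$.

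All instances are good, and we obtain one unambiguous grammar for all $p$ and $d$. A linear-time parser for it would recover $f$ in time $p^{d/2+O(1)}$ for every fixed $d$. This is the key-recovery problem for the generalised Legendre pseudorandom function. For large $d$ and general keys, the attack in \cite{KKK} takes about $p^{d-3}$ steps. We offer this example as evidence against linear time only, and do not conjecture that $p^{d-O(1)}$ is optimal.

\section{Two Unconditional Limitations}\label{sec:unconditional}

One might hope to describe all unambiguous languages by a formalism that excludes ambiguity by construction. We rule this out, with no hypothesis, for PEGs and for effectively given classes of context-free grammars.

\subsection{Unambiguous Grammars vs.~PEGs}

We recall the model of \cite{LMR}. A \emph{scaffolding automaton} has a finite control, and builds a directed graph of bounded out-degree with labels from a finite set. It starts with a single node $0$. On reading the $i$-th input symbol it examines the nodes within a fixed distance of node $i-1$. It then changes state and creates node $i$, whose edges point to examined nodes or to itself. Nodes are never modified, and the last state decides acceptance.

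\begin{theorem}[Loff, Moreira and Reis \cite{LMR}]\label{thm:lmr}
A language has a total PEG if and only if some scaffolding automaton decides its reverse.
\end{theorem}

\begin{theorem}\label{thm:peg}
There is an unambiguous context-free language $L$, with $L=L^r$, that has no total PEG.
\end{theorem}

We follow Kim and Park \cite{KP} in encoding the inner-product version of P\u{a}tra\c{s}cu's multiphase problem \cite{Patrascu}. The new point is that the addresses of Section~\ref{sec:address} make the encoding unambiguous. Where they invoke a cell-probe lower bound of Ko, we give a short direct argument, using epochs \cite{FS} and cell sampling in the manner of Larsen \cite{Larsen}.

\begin{proof}
Let $L_0$ be generated from $S$ by the following rules, where $a,b,i\in\bbF_2$:
\begin{align*}
S&\to\node\,S\,0\ \mid\ \node\,T\,S\,1\ \mid\ {[}\,E_0\,\# &
T&\to\node\,T\,T\ \mid\ [\,B\,]\\
E_i&\to a\,E_{i+ab}\,b &
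B&\to0B\ \mid\ 1B\ \mid\ \lambda\\
E_1&\to{]}\,R\,\# &
R&\to\node\,R\ \mid\ [\,B\,]\,R\ \mid\ \lambda.
\end{align*}
The text after the second $\#$ determines the rules used for $S$. Lemma~\ref{lem:address} then determines the subtrees for $T$ and the selected leaf, and the rest of the parse tree is forced. So the grammar is unambiguous. Every word of $L_0$ begins with $\node$ or an opening bracket, and ends with $0$, $1$ or $\#$. Hence $L=L_0\cup L_0^r$ is a disjoint union, and is unambiguous.

Let $M$ be a matrix with rows $M_q\in\bbF_2^n$, for $q\in\ZO^h$. Let $T_M$ be the complete tree with leaf $[\,M_q^r\,]$ at address $q$. For $x\in\bbF_2^n$ we have
\begin{equation}\label{eq:query}
T_M\,\#\,x\,\#\,q^r\in L\iff M_q\cdot x=1 .
\end{equation}
Suppose that a scaffolding automaton decides $L$. By Theorem~\ref{thm:lmr} it is enough to derive a contradiction. Constants below may depend on the automaton.

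\emph{Parameters.} Take a large integer $k$, and put $\beta=k^4$. Divide $x$ into $k$ \emph{epochs}, of lengths $\beta^k,\beta^{k-1},\dots,\beta$ from left to right. Let $n$ be their total length, and $h=\lceil2\log n\rceil=O(k\log k)$. A node belongs to an epoch if it is created while that epoch is read. To \emph{inspect} a node is to obtain its label and the numbers of the nodes it points to. The input has length $n^{O(1)}$, so this description has $O(k\log k)$ bits. Each step of the automaton can be simulated by $O(1)$ inspections.

\emph{The matrix.} Choose $M$ so that, for each epoch, any $8n$ rows restricted to that epoch have rank greater than $\ell/2$, where $\ell$ is its length. To see that this is possible, choose $M$ at random. There are at most $2^{\ell^2}$ subspaces of $\bbF_2^\ell$ and at most $2^{8nh}$ sets of $8n$ row indices. Since $h\le\ell/4$ and $\ell\le n$, the probability of failure for one epoch is at most
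\[
2^{\ell^2}\cdot2^{8nh}\cdot2^{-8n\ell/2}\le2^{-n\ell}.
\]
These probabilities sum to less than $1$.

\emph{An epoch that is rarely inspected.} Reading $\#q^r$ takes $O(h)$ inspections. So there are an epoch, of length $\ell$, and a positive integer $s=O(h/k)=O(\log k)$, such that on average over $x$ and $q$ at most $s/4$ of these inspections fall in that epoch. Fix the bits of the other epochs so that this remains true. Let $\xi\in\bbF_2^\ell$ be the bits of the chosen epoch.

Call $\xi$ \emph{light} if at least half of the queries $q$ inspect at most $s$ nodes of the epoch. By Markov's inequality, applied twice, at least $2^{\ell-1}$ values $\xi$ are light. Divide the nodes of the epoch into $\beta$ blocks of $\ell/\beta$ nodes. For each light $\xi$ there is a set $Z$ of $s$ blocks such that at least
\[
2^{h-1}/\beta^s\ge 8n
\]
queries inspect no node of the epoch outside $Z$. Here we used $2^h\ge n^2$ and $n\ge\beta^k$.

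\emph{Counting.} Assign to each light $\xi$ a message. It consists of $Z$, the descriptions of the nodes in $Z$, the descriptions of the at most $2\ell/\beta$ nodes of later epochs, and the state reached after $x$. For large $k$, its length in bits is at most
\[
O(s\log\beta)+(s+2)\,\frac{\ell}{\beta}\,O(k\log k)\le\frac{\ell}{4}.
\]
Nodes created before the epoch do not depend on $\xi$. Given the message, we can therefore simulate the automaton on each suffix $\#q^r$, giving up if it inspects a node of the epoch outside $Z$. At least $8n$ simulations finish. By \eqref{eq:query}, their answers impose on $\xi$ a system of linear equations of rank greater than $\ell/2$, and this system depends only on the message. So at most $2^{\ell/2}$ values $\xi$ share a message. Thus $2^{\ell-1}\le2^{\ell/4}\cdot2^{\ell/2}$, which is false.
\end{proof}

\subsection{Impossibility of a Hardest Unambiguous Language}

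Ambiguity is undecidable, so any decidable sufficient condition for unambiguity rejects some unambiguous grammars. One could still hope for a condition under which each unambiguous language keeps at least one grammar. There is no such condition.

\begin{theorem}\label{thm:syntax}
There is an alphabet such that, for every recursively enumerable set $\mathcal U$ of unambiguous grammars over it, some language over it has an unambiguous linear grammar but no grammar in $\mathcal U$.
\end{theorem}

The proof combines Ogden's argument for inherent ambiguity \cite{Ogden} with Semenov's method for comparing unambiguous languages when one contains the other \cite{Semenov}. We use Ogden's lemma in the following form. From a grammar $G$ one can compute $p\ge1$ such that every word of $\cL(G)$ with at least $p$ marked positions has a factorisation $x_1x_2x_3x_4x_5$, in which $x_2x_4$ contains a marked position, and
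\[
S\Rightarrow^\ast x_1Xx_5,\qquad X\Rightarrow^\ast x_2Xx_4,\qquad X\Rightarrow^\ast x_3
\]
for some non-terminal $X$.

\begin{proof}
Let $A$ be an alphabet of seven letters, disjoint from $\{0,1,a,b,c\}$. A \emph{solution} for morphisms $f,g:A^\ast\to\ZO^\ast$ is a word $w\in A^+$ with $f(w)=g(w)$. The existence of a solution is undecidable \cite{MS}, so the pairs with no solution are not recursively enumerable. Put
\[
L_{f,g}=\{w^ra^ib^ic^jf(w)\}\ \cup\ \{w^ra^ib^jc^jg(w)\},
\]
where $w\in A^+$ and $i,j\ge1$. Each of the two parts has an unambiguous linear grammar. If there is no solution the parts are disjoint, and so $L_{f,g}$ has one too.

Let $G$ be an unambiguous grammar with Ogden constant $p$. Put $N=p+p!$, $\mu=a^pb^pc^N$ and $\nu=a^Nb^pc^p$. Say that $G$ \emph{certifies} $(f,g)$ if:
\begin{itemize}
\item[(i)] every word of $\cL(G)$ lies in $A^+a^ib^jc^k\ZO^\ast$ for some $i,j,k$ with $i=j$ or $j=k$;
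\item[(ii)] $\cL(G)\cap A^+\mu\ZO^\ast=\{w^r\mu f(w)\mid w\in A^+\}$;
\item[(iii)] $\cL(G)\cap A^+\nu\ZO^\ast=\{w^r\nu g(w)\mid w\in A^+\}$.
\end{itemize}
Any unambiguous grammar for $L_{f,g}$ certifies $(f,g)$. We show that a certified pair has no solution, and that certification is decidable for unambiguous $G$. The theorem follows: if $\mathcal U$ covered all languages with unambiguous linear grammars, then searching $\mathcal U$ for certificates would enumerate exactly the pairs with no solution.

\emph{A certified pair has no solution.} Suppose $f(w)=g(w)=z$ with $w\in A^+$. By (ii), $w^r\mu z\in\cL(G)$. Mark its letters $b$ and apply Ogden's lemma. By (i), each of $x_2$ and $x_4$ lies within one of the five parts $w^r$, $a^p$, $b^p$, $c^N$, $z$. Let $x_2x_4$ contain $i$ letters $a$, $j\ge1$ letters $b$, and $k$ letters $c$.

In $x_1x_2^ex_3x_4^ex_5$, the number of $a$'s minus the number of $b$'s is $(e-1)(i-j)$. The number of $c$'s minus the number of $b$'s is $p!+(e-1)(k-j)$, which vanishes for at most one $e$. So (i) forces $i=j$, and hence $x_2=a^j$ and $x_4=b^j$, with $j\le p$. Taking $e=1+p!/j$ gives a parse tree of $w^ra^Nb^Nc^Nz$. It has a node that covers some $a$, no $c$, and more than $p!$ letters $b$.

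In the same way, (iii) gives a parse tree of this word with a node that covers some $c$, no $a$, and more than $p!$ letters $b$. Since $N\le2\cdot p!$, the two covered intervals overlap, and neither contains the other. They cannot occur in one tree, so $G$ is ambiguous, a contradiction.

\emph{Certification is decidable.} Condition (i) is an inclusion in a regular language, together with a Presburger condition on the Parikh image of $\cL(G)$. Both are decidable. Conditions (ii) and (iii) are alike, so consider (ii). The product of $G$ with a deterministic finite automaton is an unambiguous grammar $G'$ for the left-hand side. If its language is empty, (ii) fails. Otherwise remove its useless symbols.

We first test inclusion in the right-hand side. Define a morphism $\theta$ into $\mathrm{SL}_2(\mathbb Z)$ by
\[
\theta(0)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\theta(1)=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
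\theta(\alpha)=\theta(f(\alpha))^{-1}\quad(\alpha\in A),
\]
sending $a,b,c$ to the identity. It is injective on $\ZO^\ast$, so $\theta(w^r\mu z)=\theta(f(w))^{-1}\theta(z)$ is the identity exactly when $z=f(w)$. Thus we must test whether $\theta$ sends all of $\cL(G')$ to the identity. If it does, then by cancellation all words derived from any one non-terminal have the same image. So choose one word for each non-terminal, and assign its image to that non-terminal. Inclusion holds if and only if the starting symbol receives the identity and the two sides of every rule have the same image.

Given inclusion, we test equality. Give weight $1/(2|A|)$ to each letter of $A$ and weight $1$ to every other letter, and multiply weights along words. The right-hand side of (ii) has total weight $\sum_{k\ge1}2^{-k}=1$. Hence equality holds if and only if $\cL(G')$ has total weight $1$. The total weights of the parse trees rooted at the various non-terminals form the least non-negative solution of the polynomial system given by the rules. Since $G'$ is unambiguous, the value at the starting symbol is the weight of $\cL(G')$. Since no symbol is useless, all the other values are finite too. Whether the value at the starting symbol is $1$ is therefore a first-order statement about the real field, and is decidable by Tarski's theorem.
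\end{proof}

Greibach \cite{Greibach} found a context-free language of which every context-free language is an inverse homomorphic image, up to the empty word. There is no such language within the deterministic languages \cite{Greibach74}, nor within the linear ones \cite{BN}. We obtain the same answer for the unambiguous languages.

\begin{corollary}\label{cor:hardest}
There is no unambiguous language $H$ such that every unambiguous language not containing $\lambda$ equals $h^{-1}(H)\setminus\{\lambda\}$ for some morphism $h$.
\end{corollary}

\begin{proof}
Inverse morphisms and intersections with regular languages preserve unambiguity, by effective constructions \cite{GU}. Starting from one unambiguous grammar for $H$, and running over all morphisms $h$, we would enumerate a set of grammars that contradicts Theorem~\ref{thm:syntax}.
\end{proof}

\end{document}
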